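\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathfrak M}
\newcommand{\T}{\mathcal T}
\newcommand{\Lim}{\mathcal L}

\begin{document}
\title{Finitely Many Connection Probabilities Determine\\ the Scaling Limit of Critical Planar Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
\textbf{Abstract:} For independent planar percolation with the Russo--Seymour--Welsh one-arm bound, we show that renormalization closes on finitely many numbers. There is a finite list of polygons, depending only on the constants in that bound, whose dilates control the connection probabilities in every domain and at the next scale, with Lipschitz dependence. No symmetry, self-duality or integrability is used, and the models compared need not be close. Consequently, the set of all scaling limits of all such models has finite box-counting dimension, and a scale invariant limit is determined by finitely many numbers. On a periodic lattice, such as $\mathbb Z^2$ with site percolation, convergence to SLE$_6$ follows from convergence to the expected values in finitely many polygons. The universality conjecture itself is not proved.

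\textbf{Keywords:} Universality, percolation, renormalization, Cardy's Formula.
\end{quote}

\section{Introduction}

The universality conjecture \cite{LPS} asserts that all critical planar percolation models have the same scaling limit, up to a linear map. Behind it lies the expectation that renormalization forgets all but finitely many parameters. Langlands and his coauthors proposed crossing probabilities as coordinates for this picture and studied finite approximations to it \cite{LPPS,LL}. We prove that finitely many such coordinates suffice exactly, for all independent planar models with box-crossing estimates. There are three parts to this.
1) If two models agree in the dilates of finitely many fixed polygons, they agree in all domains, including slit domains.
2) Their discrepancy in these polygons at one scale is bounded linearly by the discrepancies at smaller scales.
3) The set of all scaling limits is therefore finite dimensional.

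Cardy's Formula is known for site percolation on the triangular lattice \cite{S1} and for the flower models of \cite{CL}. Recent preprints establish it for bond percolation on $\mathbb Z^2$ \cite{O1} and for Voronoi percolation \cite{O2}, and isoradial bond models are compared with one another in \cite{GM,DKKMO}. These results rest on exact colour symmetry or on integrability; see \cite{Be} for the obstacles on other lattices. For a general model, Binder, Chayes and Lei \cite{BCL1,BCL2}, following \cite{S2}, deduce convergence to SLE$_6$ from Cardy's Formula in all the domains that the exploration can produce. For a model such as site percolation on $\mathbb Z^2$, what is known about the limits comes from compactness \cite{AB,SS,KS}. Compactness lets finitely many observables determine a limit up to an error $\e$, but gives no control on their number as $\e\to0$. To our knowledge, no exact finite determination was known.

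Our result falls short of the conjecture. The conjecture predicts a two-parameter family of limits, whereas we obtain a finite, non-explicit bound on the dimension. The proof needs only two properties of the models:
\begin{itemize}
\item independence of the colours of different cells;
\item a power-law bound on monochrome crossings of annuli.
\end{itemize}
Its starting point is an elementary identity (Lemma \ref{identity}) in which the two models explore disjoint parts of one domain. The arguments with extremal crossings are classical \cite{K,SS,GPS}. The form of the conclusion and the final covering argument are borrowed from the theory of determining modes and attractors for dissipative equations \cite{FP,La}.

Section \ref{main} states the Main Theorem and derives it from a few lemmas. Section \ref{proofs} proves the lemmas. Section \ref{models} applies the theorem to planar lattices and to SLE$_6$.

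\section{Finite Determination of the Scaling Limit}\label{main}

\subsection{Planar Percolation: Models, Polygons and Patterns}

A \emph{tiling} is a locally finite decomposition of the plane into closed polygonal cells of diameter at most $1$, in which three cells meet at each vertex and two cells share at most one edge. Cells may be arbitrarily small. A \emph{model} $P$ colours the cells of a tiling blue or yellow independently, with probabilities in $[0,1]$ that may depend on the cell. Fix $C_0\ge1$ and $\alpha\in(0,1]$. Let $\M$ be the class of models such that, for all $z\in\mathbb C$ and $1\le r<R$,
\begin{equation}\label{arm}
P\big(\text{a monochrome path meets both }B(z,r)\text{ and }\mathbb C\setminus B(z,R)\big)\le C_0(r/R)^\alpha .
\end{equation}
Constants $c,C>0$ may change from line to line. They depend only on $C_0$, $\alpha$ and their subscripts.

A \emph{polygon} is a finite union $\Pi$ of cells which is a closed topological disc, together with a colouring of its boundary edges. The colour may change only at vertices that belong to a single cell of $\Pi$. These changes are the \emph{corners}, and they cut $\partial\Pi$ into \emph{sides}. With $2n\ge2$ corners the \emph{complexity} is $\kappa(\Pi)=n-1$; with no corners it is $0$. A set of cells \emph{touches} a side if one of its cells has an edge on that side.

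Two sides of the same colour are \emph{linked} if a path of cells of that colour touches both. The \emph{pattern} of $\Pi$ is the partition of the sides generated by the links. By planar duality it has exactly $n+1$ classes. It is deterministic if $\kappa=0$, and for $\kappa=1$ it records whether a conformal rectangle is crossed. The \emph{width} $w(\Pi)$ is the least diameter of a connected set of cells touching four different sides. We replace it by $1$ if it is smaller, and put $w=\infty$ if $\kappa=0$.

Given $P,P'\in\M$ on a common tiling, let $\delta(\Pi)\le2$ be the $\ell^1$ distance between the laws of the pattern under $P$ and $P'$. For a function $X$ of the colours and a partial colouring $\xi$, put
\[
\Delta_X(\xi)=\E[X\mid\xi]-\E'[X\mid\xi].
\]
Here conditioning means that the colours of $\xi$ are imposed and the other cells are sampled independently.

Suppose that the cells of $\xi$, together with $\partial\Pi$, form a connected set. The components of the remaining cells are polygons once each boundary edge receives the colour behind it. We call them the \emph{pieces} of $\xi$. The pattern of $\Pi$ is a function of $\xi$ and of the patterns of the pieces, which are independent. Hence, if $X$ is a function of the pattern with $|X|\le1$,
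\begin{equation}\label{pieces}
|\Delta_X(\xi)|\le\min\Big\{2,\sum_{\text{pieces }\Pi'}\delta(\Pi')\Big\},\qquad\text{and}\qquad \delta(\Pi)=\max_X\Delta_X(\varnothing).
\end{equation}

\subsection{Scaling Limits: Definitions and Notation}

A \emph{shape} $T$ is a Jordan domain bounded by finitely many axis-parallel segments, with its boundary cut into at least four alternately coloured arcs. A polygon is \emph{within $\theta$ of $rT$} if some colour-preserving homeomorphism from its boundary to the boundary of a translate of $rT$ moves no point by more than $\theta$. A \emph{copy of $T$ at scale $r$} is a polygon within $\sqrt r$ of $rT$. Copies exist near every translate once $r$ is large.

A \emph{scaling limit} is an assignment of a law $\pi(T)$ on patterns to every shape $T$, with the following property. There are models $P_m\in\M$, each on its own tiling, and scales $r_m\to\infty$, such that the law under $P_m$ of the pattern of $\Pi_m$ tends to $\pi(T)$ whenever $\Pi_m$ is within $o(r_m)$ of $r_mT$. Thus limits are translation invariant by definition. Let $\Lim$ be the set of all scaling limits. It contains the subsequential limits of every periodic model in $\M$ (\S\ref{lattices}).

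We also use conformal coordinates. A polygon $\Pi$ with $\kappa\ge1$ is \emph{$\sigma$-regular} if there is a conformal map $f$ from $\D$ onto its interior for which every side corresponds to an arc of length at least $\sigma$. We then write $r=|f'(0)|$, and measure distances \emph{in the disc} by applying $f^{-1}$. Two standard distortion estimates \cite{P} will be used:
\begin{itemize}
\item[(K1)] a connected subset of $\overline\D$ of diameter $t$ has an image of diameter at least $crt^2$;
\item[(K2)] every arc of $\partial\D$ of length $h$ contains a point $\zeta$ with $f([0,\zeta])\subset B(f(0),C_hr)$.
\end{itemize}
By (K1), cells have diameter at most $\mu=Cr^{-1/2}$ in the disc. A polygon $\Pi'\subset\Pi$ is \emph{$\rho$-close} to $\Pi$ if a colour-preserving homeomorphism $\partial\Pi\to\partial\Pi'$ moves no point by more than $\rho$ in the disc. For $\rho\le\sigma/10$, (K1) and (K2) give
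\begin{equation}\label{wr}
w(\Pi')\ge c_\sigma r,\qquad w(\Pi)\le C_\sigma(r+1).
\end{equation}

\subsection{Statement of the Main Theorem and Lemmas}

\begin{mainthm}
Given $C_0$ and $\alpha$, there are a finite set $\T$ of shapes and positive constants $\gamma,k_0,A,A_1,A_2,\dots$ with the following properties. For $P,P'\in\M$ on a common tiling and integers $k\ge k_0$, put
\begin{align*}
e_k&=\sup\{\delta(\Pi):\Pi\text{ is a copy of some }T\in\T\text{ at scale }2^k\},\\
\hat e_k&=\max\Big\{2^{-\gamma k},\ \max_{k_0\le j\le k}2^{-\gamma(k-j)}e_j\Big\}.
\end{align*}
\begin{itemize}
\item[(i)] Every polygon of complexity $\kappa\ge1$ and diameter at most $2^k$ satisfies
\[
\delta(\Pi)\le A_\kappa\big(2^k/w(\Pi)\big)^\gamma\,\hat e_k .
\]
\item[(ii)] $e_{k+1}\le A\hat e_k$.
\end{itemize}
For $\pi,\pi'\in\Lim$, put $d(\pi,\pi')=\sup_{j\le0}2^{\gamma j}\max_{T\in\T}\|\pi(2^jT)-\pi'(2^jT)\|_1$.
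\begin{itemize}
\item[(iii)] For every shape $T$ there is a constant $A_T$ such that $\|\pi(T)-\pi'(T)\|_1\le A_T\,d(\pi,\pi')$. In particular $d$ is a metric, and a scale invariant limit is determined by the finitely many numbers $\pi(T)$, $T\in\T$.
\item[(iv)] The metric space $(\Lim,d)$ has finite upper box-counting dimension.
\end{itemize}
\end{mainthm}

An \emph{exploration} of a set $U$ of cells reveals some cells of $U$ one at a time, each decision depending only on the colours it has already seen.

\begin{lemma}[Two-Model Identity]\label{identity}
Let $U$ and $V$ be disjoint finite sets of cells. Let $\xi$ be the result of an exploration of $U$ under $P$, and $\eta$ the result of an independent exploration of $V$ under $P'$. Then
\[
\Delta_X(\varnothing)=\E\big[\Delta_X(\xi)+\Delta_X(\eta)-\Delta_X(\xi\cup\eta)\big].
\]
\end{lemma}
\begin{proof}
Let $g(\cdot)=\E[X\mid\cdot\,]$. For fixed $\eta$, averaging over $\xi$ turns $g(\xi\cup\eta)$ into $g(\eta)$ and $g(\xi)$ into $g(\varnothing)$. So $g(\varnothing)-g(\xi)-g(\eta)+g(\xi\cup\eta)$ has mean zero. The same holds for $\E'[X\mid\cdot\,]$, by averaging over $\eta$ first. Subtract the two.
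\end{proof}

We fix $\gamma>0$ so small that
\[
32\gamma<\alpha^2,\qquad 4\gamma<c_0,\qquad 2\gamma/\alpha<c_1 .
\]
The exponents $c_0$ and $c_1$ come from Lemma \ref{caps} and the proof of Corollary \ref{growth}, and do not depend on $\gamma$.

Fix $P$, $P'$ and an ambient polygon $\Lambda$. Put $D_0=1$ and
\[
D_\kappa=\max\Big\{1,\ \max\big\{\delta(\Pi)\,w(\Pi)^\gamma/\kappa(\Pi):\ \Pi\subset\Lambda,\ 1\le\kappa(\Pi)\le\kappa\big\}\Big\},
\]
where $\Pi$ may carry any boundary colouring. These numbers are finite. No constant below depends on $P$, $P'$ or $\Lambda$.

\begin{lemma}[Necks]\label{neck}
Let $\Pi\subset\Lambda$ have complexity $\kappa\ge1$ and two non-adjacent sides at extremal distance at least $L$. Then
\[
\delta(\Pi)\,w(\Pi)^\gamma/\kappa\le C\kappa^{2\gamma/\alpha}\big(D_{\kappa-1}+e^{-cL}D_\kappa\big).
\]
\end{lemma}

Map three corners of a polygon to the cube roots of unity. A side of small length $\sigma$ is then at distance at least $c$ from one of the three arcs between these roots. Consequently,
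\begin{equation}\label{dichotomy}
\text{a polygon that is not $\sigma$-regular satisfies Lemma \ref{neck} with }L=c\log(1/\sigma)-C.
\end{equation}

\begin{cor}[Many Sides]\label{growth}
There are constants $M$ and $C_1\ge1$ such that the following holds with $G(\kappa)=\kappa\,(C_1\kappa^{2\gamma/\alpha})^\kappa$. Any family of polygons in $\Lambda$ with total complexity at most $\kappa$ and widths at least $w$ satisfies $\sum\delta(\Pi)\le G(\kappa)D_M\,w^{-\gamma}$.
\end{cor}
\begin{proof}
A polygon of complexity $\kappa$ is not $(4/\kappa)$-regular. By \eqref{dichotomy}, Lemma \ref{neck} applies to it with $e^{-cL}\le C\kappa^{-c_1}$. For $\kappa$ larger than some $M$, the coefficient of $D_\kappa$ in the lemma is therefore at most $1/2$. This gives $D_\kappa\le C_1\kappa^{2\gamma/\alpha}D_{\kappa-1}$. Iterate.
\end{proof}

\begin{lemma}[Moving the Boundary]\label{moving}
Given $\sigma,\e>0$, there are $\rho,r_0,A>0$ with the following property. Let $\Pi\subset\Lambda$ be $\sigma$-regular, with $r\ge r_0$ and complexity $\kappa\le M$. Let $\widetilde\Pi$ be $\rho$-close to $\Pi$ and lie in its interior. Then
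\[
\delta(\Pi)\,r^\gamma\le\delta(\widetilde\Pi)\,r^\gamma+\e D_M+AD_{\kappa-1}.
\]
\end{lemma}

\begin{lemma}[Cutting]\label{cutting}
Given $\sigma$, there are $c_\sigma,C_\sigma,r_0>0$ with the following property. Let $\Pi$ be $\sigma$-regular with $r\ge r_0$, and let $B\ge1$. Suppose that $\delta(\Pi')\le B\,G(\kappa(\Pi'))\,w(\Pi')^{-\gamma}$ for every polygon $\Pi'\subset\Pi$ of area at most $\operatorname{area}(\Pi)-c_\sigma r^2$. Then $\delta(\Pi)\le C_\sigma Br^{-\gamma}$.
\end{lemma}

\subsection{Proof of the Main Theorem}

The steps are as follows.
\begin{itemize}
\item[I.] Choose test shapes for one value of the complexity.
\item[II.] Induct on the complexity, proving (i).
\item[III.] Pass from one scale to the next, proving (ii).
\item[IV.] Take limits, proving (iii).
\item[V.] Count, proving (iv).
\end{itemize}
For a finite set $\T$ of shapes, call a copy of a member of $\T$ at a scale $2^j$, $j\ge k_0$, a \emph{test polygon}. Let $\Phi(\Lambda)$ be the maximum of $1$ and of $2^{\gamma j}\delta(\Pi)$ over the test polygons $\Pi\subset\Lambda$.

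\medskip\noindent$\diamond$ I.] We claim that for $1\le\kappa\le M$ and $\e>0$ there are a finite $\T$ and a constant $A$ such that
\begin{equation}\label{step}
D_\kappa\le\e D_M+A\big(D_{\kappa-1}+\Phi(\Lambda)\big).
\end{equation}
Let $\Pi\subset\Lambda$ have complexity $\kappa$. By \eqref{dichotomy} we can choose $\sigma$ so that Lemma \ref{neck} gives the required bound on $\delta(\Pi)w(\Pi)^\gamma$ unless $\Pi$ is $\sigma$-regular. If $\Pi$ is $\sigma$-regular and $r$ is bounded, then $w(\Pi)$ is bounded by \eqref{wr} and the bound is trivial. Otherwise take $\rho$ from Lemma \ref{moving}, with $\e$ divided by a large constant depending on $\sigma$. In view of \eqref{wr}, it remains to find a $\rho$-close test polygon inside $\Pi$, at a scale comparable to $r$.

Choose $j$ so that $\tilde f=2^{-j}(f-f(0))$ has $10\le|\tilde f'(0)|<20$. Such univalent maps, with $\sigma$-separated marked points on the circle, form a compact set for locally uniform convergence. For each member there is a shape $T$, compactly contained in $\tilde f(\D)$, such that $\tilde f^{-1}(\partial T)$ is within $\rho/2$ of the coloured unit circle. The same $T$ works, with $3\rho/4$, for all nearby members. A finite subcover provides $\T$. For large $r$, a copy of the appropriate $T$ placed along $2^jT+f(0)$ is $\rho$-close to $\Pi$. This proves \eqref{step}.

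By the Koebe theorem these shapes have diameter at least $2$. Any later increase of $k_0$ only enlarges the range of bounded $r$, and hence the constant $A$.

\medskip\noindent$\diamond$ II.] By induction on $\kappa\le M$, for every $\e>0$ there are a finite $\T$ and a constant $A$ such that $D_\kappa\le\e D_M+A\Phi(\Lambda)$. For $\kappa=0$ this is trivial. For the inductive step, apply \eqref{step} with $\e/2$, obtaining a constant $A'$. Then apply the induction hypothesis with $\e/(2A')$, and take the union of the two sets of shapes.

Now take $\kappa=M$ and $\e=1/2$. This fixes $\T$ and, since $D_M$ is finite, gives $D_M\le C\Phi(\Lambda)$. Applying Corollary \ref{growth} with $\Lambda=\Pi$, we find for every polygon
\begin{equation}\label{all}
\delta(\Pi)\le C\,G(\kappa(\Pi))\,\Phi(\Pi)\,w(\Pi)^{-\gamma}.
\end{equation}
If $\operatorname{diam}\Pi\le2^k$, the test polygons inside $\Pi$ have $j\le k$. So $\Phi(\Pi)\le2^{\gamma k}\hat e_k$, which proves (i).

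\medskip\noindent$\diamond$ III.] Conformal maps onto Jordan domains depend continuously on the boundary curve (Rad\'o's theorem \cite{P}). So, for $k_0$ large, every test polygon at scale $2^j$ is $\sigma$-regular with a fixed $\sigma$, has $r$ comparable to $2^j$, and has area comparable to $4^j$.

Let $\Psi(a)$ be the supremum of $1$ and of $2^{\gamma j}\delta(\Pi)$ over all test polygons of area at most $a$. Lemma \ref{cutting} and \eqref{all} give $\Psi(a)\le C\Psi((1-c)a)$. After a bounded number of iterations, the area drops from that of any test polygon at scale $2^{k+1}$ to below that of every test polygon at scales $2^j$, $j>k$. Hence $2^{\gamma(k+1)}e_{k+1}\le C2^{\gamma k}\hat e_k$, which is (ii).

\medskip\noindent$\diamond$ IV.] Let $\pi,\pi'\in\Lim$. Shrink the models in the two defining sequences so that both are observed at the same scales $2^{k_m}\to\infty$. Shrinking preserves \eqref{arm}. Then put the two $m$th models on a common tiling, as in \S\ref{lattices}. This multiplies $C_0$ by an absolute constant, and we take $\T$ and $\gamma$ for that larger class. Put
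\[
x_k(\pi)=\big(\pi(2^kT)\big)_{T\in\T},\qquad d_k(\pi,\pi')=\sup_{j\le k}2^{-\gamma(k-j)}\|x_j(\pi)-x_j(\pi')\|,
\]
where the norm is the maximum of the $\ell^1$ norms. Thus $d=d_0$. For each fixed $k$ we have $e_{k_m+k}\to\|x_k(\pi)-x_k(\pi')\|$, and therefore $\hat e_{k_m+k}\to d_k$. Part (ii) becomes
\begin{equation}\label{rg}
\|x_{k+1}(\pi)-x_{k+1}(\pi')\|\le A\,d_k(\pi,\pi').
\end{equation}
So $d_k\le\max(1,A)^kd_0$ for $k\ge0$. Part (i) gives $\|\pi(T)-\pi'(T)\|_1\le C_Td_k$ whenever $\operatorname{diam}T<2^k$. This proves (iii).

\medskip\noindent$\diamond$ V.] The vectors $x_k$ lie in a normed space of fixed finite dimension. In that space there is a number $B$ such that, for every $\e$, any set of diameter at most $A\e$ splits into $B$ sets of diameter at most $2^{-\gamma}\e$. Also,
\[
d_{k+1}=\max\{2^{-\gamma}d_k,\ \|x_{k+1}(\pi)-x_{k+1}(\pi')\|\}.
\]
By \eqref{rg}, a subset of $\Lim$ of $d_k$-diameter at most $\e$ therefore splits into $B$ sets of $d_{k+1}$-diameter at most $2^{-\gamma}\e$. Start at $k=-m$, where $\Lim$ has diameter at most $2$. After $m$ steps, $\Lim$ is covered by $B^m$ sets of $d$-diameter at most $2^{1-\gamma m}$. Its upper box-counting dimension is thus at most $\gamma^{-1}\log_2B$. \qed

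\section{Properties of Typical Explorations}\label{proofs}

To apply Lemma \ref{identity} and \eqref{pieces}, we must control the complexities and widths of the pieces that an exploration leaves. All estimates in this section hold for every model in $\M$.

\subsection{Peeling}

To \emph{peel} is to reveal the cell at a corner of one of the current pieces.

\begin{lemma}[Roots]\label{roots}
In any sequence of peeling steps starting from a polygon $\Pi$, the total complexity of the pieces does not increase. Moreover, each side $S$ of each piece can be given a \emph{root}, so that the following hold.
\begin{itemize}
\item[(a)] The root is a connected monochrome set made of revealed cells and at least one side of $\Pi$. It contains the cell or side of $\Pi$ behind every edge of $S$.
\item[(b)] Different sides of one piece have disjoint roots.
\item[(c)] Suppose a cell $v$ was revealed at a corner $x$. Any root containing $v$ contains the root of the side of the colour of $v$ that ended at $x$.
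\end{itemize}
\end{lemma}
\begin{proof}
Initially each side is its own root. Suppose that $v$, revealed at the corner $x$ of a piece $\Pi'$, is blue. Each new piece is bounded by an arc of $\partial v$ and an arc of $\partial\Pi'$. The latter avoids $x$, so it meets each side of $\Pi'$ in at most one interval. The sides of the new piece are therefore of three kinds:
\begin{itemize}
\item one blue side containing the arc of $\partial v$;
\item entire blue sides of $\Pi'$ that $v$ does not touch;
\item parts of distinct yellow sides of $\Pi'$.
\end{itemize}
For the first, take as root the union of $v$ and the roots of all blue sides touched by $v$. The others inherit their roots. The total complexity of the new pieces equals the number of blue sides not touched by $v$, which is at most $\kappa(\Pi')$.
\end{proof}

Let $\kappa=\kappa(\Pi)\ge1$, and let $s_1,s_2$ be adjacent sides. The \emph{corner exploration} in a set $U$ starts by peeling between $s_1$ and $s_2$. Suppose that a piece of complexity $\kappa$ remains. Its roots then contain one side of $\Pi$ each, and by the preceding proof these occur in the original cyclic order. We name its sides accordingly and peel again between $s_1$ and $s_2$.

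The exploration \emph{succeeds}, and stops, when all pieces have complexity less than $\kappa$. It \emph{fails}, and stops, if the next cell to be revealed is outside $U$. Every cell that is revealed, or is next to be revealed, is joined to each $s_i$ by a possibly empty path of revealed cells of the colour of $s_i$.

For a corner exploration $\xi$, let $\mathcal B_\xi(d)$ be the event that some revealed cell belongs to a connected set of cells of $\Pi$, of diameter at most $d$, which touches two sides other than $s_1,s_2$.

\begin{lemma}[Small Widths]\label{junction}
For $d\ge1$, we have $P(\mathcal B_\xi(d))\le C\kappa^2(d/w(\Pi))^\alpha$.

Moreover, consider any sequence of peeling steps that includes those of $\xi$. Let $J$ be a connected set of unrevealed cells, of diameter at most $d$, touching four sides of a piece. If $J$ is adjacent to no revealed cell, it touches four sides of $\Pi$. If it is adjacent to a cell of $\xi$ and to no revealed cell outside $\xi$, then $\mathcal B_\xi(d+1)$ occurs.
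\end{lemma}
\begin{proof}
Fix sides $a,a'$ such that $s_1,s_2,a,a'$ are distinct and in this cyclic order. Among the connected sets of diameter at most $d$ touching $a$ and $a'$, let $J_0$ be one that touches $a$ at the earliest possible edge. This choice is deterministic.

Suppose that another such set $J$ contains a revealed cell, and let $\beta_i$ be the path joining that cell to $s_i$. The connected set $\beta_i\cup J$ touches $s_i$, and touches $a$ no earlier than $J_0$ does. By planarity it meets $J_0$. So each non-empty $\beta_i$ comes within $2d$ of a fixed point of $J_0$. The set $\beta_1\cup\beta_2\cup J$ touches four sides, so some $\beta_i$ has diameter at least $(w(\Pi)-d)/2$. Apply \eqref{arm} and sum over $a,a'$.

For the second part, Lemma \ref{roots}(c) and induction show that a root containing a cell of $\xi$ contains $s_1$ or $s_2$. At least two of the four roots contain neither. The set $J$ touches the corresponding sides along edges of $\partial\Pi$, and these edges lie on two distinct sides other than $s_1,s_2$. Adding an adjacent cell of $\xi$ to $J$ gives $\mathcal B_\xi(d+1)$. If $J$ is adjacent to no revealed cell, Lemma \ref{roots}(b) gives four distinct sides of $\Pi$.
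\end{proof}

In particular, the least width $w_*$ of the pieces of $\xi$ satisfies
\begin{equation}\label{moment}
P(w_*\le d)\le C\kappa^2(d/w(\Pi))^\alpha\quad(d\ge1),\qquad\text{and hence}\qquad\E\big(w(\Pi)/w_*\big)^{2\gamma}\le C\kappa^{4\gamma/\alpha}.
\end{equation}

\subsection{Crossing Estimates in Conformal Coordinates}

\begin{lemma}[Length--Area]\label{area}
There is a constant $L_0$ with the following property. Let $u$ be harmonic in a polygon, apart from at most one logarithmic pole. Suppose that its level sets $\ell_\tau$, $a<\tau<b$, are connected, have Euclidean diameter at least $1$, and satisfy $\int_{\ell_\tau}|\nabla u|\le2\pi$.
\begin{itemize}
\item[(a)] If a connected set meets $\ell_\tau$ for all $\tau$ in a subinterval of length at least $L_0$, its diameter is at least twice the infimum of the diameters of these level sets.
\item[(b)] The probability that one monochrome path meets all the $\ell_\tau$ is at most $Ce^{-c(b-a)}$.
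\end{itemize}
\end{lemma}
\begin{proof}
Let $m$ be the diameter of the set in (a), $d\ge1$ the infimum, and $W$ the $d$-neighbourhood of the set. Each of the level sets has length at least $d/2$ in $W$. By Cauchy--Schwarz,
\[
d^2/4\le2\pi\int_{\ell_\tau\cap W}|\nabla u|^{-1}.
\]
Integrating in $\tau$ gives $L_0d^2/4\le2\pi\operatorname{area}(W)\le2\pi^2(m+d)^2$. So $m/d$ is as large as we wish when $L_0$ is large, which proves (a).

A monochrome curve traversing an interval of length $L_0$ meets a fixed level set of diameter at most $2d$. By \eqref{arm}, such a curve exists with probability at most $1/2$ if $L_0$ is large. By (a), no cell traverses such an interval. The events for alternate intervals are therefore independent, and (b) follows.
\end{proof}

Apply this to $u=\log|f^{-1}-z|$, $z\in\overline\D$. By (K1) its hypotheses hold for radii between $\mu$ and $1$, after enlarging the constant in $\mu$. So, with balls taken in the disc,
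\begin{equation}\label{discarm}
P\big(\text{a monochrome path joins }B(z,t)\text{ to the complement of }B(z,t')\big)\le C(t/t')^c
\end{equation}
for $\mu\le t<t'\le1$.

\subsection{Necks}

\begin{proof}[Proof of Lemma \ref{neck}]
Write $w=w(\Pi)$, and let $s,s'$ be the two sides. We may assume that $L$ is their exact extremal distance. We may also assume that $L$ and $w$ are large, since otherwise the claim is trivial. Map $\Pi$ conformally onto $(0,L)\times(0,1)$, with $s$ and $s'$ as the vertical sides, and let $u$ be the real part of the map.

\emph{Case 1: some level set $\ell$ has diameter less than $1$.} Its ends lie on non-adjacent sides $a,a'$. Let $I_1,I_2$ be the two boundary arcs complementary to $a\cup a'$. Let $\Pi_1$ be $\Pi$ with $I_2$ recoloured like $a$, and define $\Pi_2$ in the same way with $I_1$ recoloured. Both polygons have width at least $w$ and complexity less than $\kappa$. Their complexities add up to at most $\kappa$.

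By the definition of width, one of the arcs, say $I_1$, cannot be joined to $\ell$ by a connected set of diameter less than $w/3$. Consider the cells within distance $\sqrt w$ of $\ell$, and take their component containing $\ell$. Let $V$ consist of this component and all cells on the $I_2$ side of $\ell$. Let $U$ consist of the other cells.

By \eqref{arm}, outside an event of probability $Cw^{-\alpha/2}$, no monochrome path from $I_1$ meets $V$ and none from $I_2$ meets $U$. The patterns of $\Pi_1$ and $\Pi_2$ can then be read from $U$ and from $V$ respectively. Together they determine the pattern of $\Pi$: there are no links between $I_1$ and $I_2$, and if $a,a'$ have the same colour they lie in one class by duality. Since $U$ and $V$ are disjoint,
\[
\delta(\Pi)\le\delta(\Pi_1)+\delta(\Pi_2)+Cw^{-\alpha/2}\le C\kappa D_{\kappa-1}w^{-\gamma}.
\]

\emph{Case 2: all level sets have diameter at least $1$.} By Lemma \ref{area}(a), $u$ varies by at most $L_0$ on a cell. Let $U$ be the set of cells on which $u\le L/3$, and $V$ the set of cells on which $u\ge2L/3$. Let $\xi$ be a corner exploration in $U$ from an end of $s$, run under $P$. Let $\eta$ be a corner exploration in $V$ from an end of $s'$, run under $P'$.

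A failure produces a monochrome path along which $u$ varies by at least $L/3-L_0$. So the event $\mathcal F$ that one of the explorations fails has probability at most $Ce^{-cL}$. The steps of one exploration remain peeling steps when performed after the other. Thus, for each of $\xi$, $\eta$ and $\xi\cup\eta$, the pieces have total complexity at most $\kappa$. Off $\mathcal F$, each piece has complexity less than $\kappa$.

We claim that the least width $w_*$ of all these pieces satisfies \eqref{moment}. By Lemma \ref{junction}, it suffices to consider a connected set $J$ of diameter at most $d$ adjacent both to a cell of $\xi$ and to a cell of $\eta$. Fix a level set $\ell$ in the middle third whose diameter is at most twice the infimum there. The union of $J$ and these two cells meets $\ell$, and $\operatorname{diam}\ell\le d+2$ by Lemma \ref{area}(a).

Add to this union the cells along $\ell$ and the two monochrome paths leading to $s$ and $s'$. The result is connected and touches four sides. So one of the two paths comes within $Cd$ of $\ell$ and has diameter at least $w/2-Cd$. This has probability at most $C(d/w)^\alpha$, which proves the claim.

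Now Lemma \ref{identity} and \eqref{pieces} give
\[
\delta(\Pi)\,w^\gamma/\kappa\le3\,\E\big[(w/w_*)^\gamma(D_{\kappa-1}+\mathbf 1_{\mathcal F}D_\kappa)\big],
\]
and the lemma follows from Cauchy--Schwarz.
\end{proof}

\subsection{Caps}\label{capsection}

For the rest of this section, $\Pi$ is $\sigma$-regular and distances are measured in the disc unless they are called Euclidean. Let $h\le\sigma/100$, let $\rho$ be small compared with $h$, and let $r$ be so large that $\mu\le\rho$. Let $\Pi'$ be $\rho$-close to $\Pi$; it may equal $\Pi$.

Let $y$ be a corner. Let $I$ be an arc of the circle that contains $y$ and is at arc distance at least $\sigma/2$ from the other corners. Put
\[
Z(a)=\{te^{i\theta}:\ 1-a\le t\le1,\ e^{i\theta}\text{ is within arc distance $a$ of }I\}.
\]
Approximate $\partial Z(h)\cap\D$ and $\partial Z(2h)\cap\D$ by paths of edges and erase loops. This gives crosscuts $\lambda$ and $\lambda'$ of $\Pi'$ that follow these curves to within $C\mu$. In particular, two points of $\lambda'$ at distance at most $t$, where $t\ge\mu$, bound a subarc of diameter at most $Ct$.

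The \emph{cap} $V$ is the part of $\Pi'$ that $\lambda'$ cuts off around $y$. The \emph{collar} $Q\subset V$ is the part between $\lambda$ and $\lambda'$. Besides $\lambda$ and $\lambda'$, the collar has two monochrome \emph{lateral} boundaries, which we call lower and upper.

The \emph{cap exploration} first reveals all of $V\setminus Q$, leaving a single piece $\Pi^\circ$. It then peels, in a fixed order, at corners whose cell lies in $Q$, until there are none. We allow either one cap, or two caps at distance at least $h$ from each other, each explored under its own model. Let $N$ be the largest number of disjoint monochrome paths that cross a collar from $\lambda$ to $\lambda'$.

\begin{lemma}[Caps]\label{caps}
Let $r$ be large in terms of $h$.
\begin{itemize}
\item[(a)] Only one piece $\Pi^*$ has corners, and $\kappa(\Pi^*)\le\kappa(\Pi)+N$. The pattern of $\Pi'$ does not depend on the unrevealed cells of the caps.
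\item[(b)] $\E N\le C_h$, and $P(N\ge k)\le C_h^k\,k^{-\alpha k/4}$ for $k\le r$.
\item[(c)] $P(w(\Pi^*)\le d)\le C_h(d/r)^{c_0}$ for $d\ge1$, where $c_0>0$ does not depend on $h$ or $\sigma$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The \emph{bulk}, meaning $\Pi'$ minus the caps, is connected and unrevealed. It therefore lies in one piece $\Pi^*$. All remaining corners are at cells of the bulk. They cut the boundary of the bulk into arcs, which correspond to the sides of $\Pi^*$. Each component of $\Pi^*\cap Q$ lies between one such arc and the corresponding side. So every unrevealed component of a cap touches only one side, and its colours are irrelevant.

Let $S_1,\dots,S_m$ be the arcs that meet $\lambda'$, from lower to upper, and take roots relative to $\Pi^\circ$. The roots of $S_1$ and $S_m$ contain the two lateral boundaries. The roots of the other $S_i$ are disjoint from these and from one another. Hence they contain disjoint monochrome paths from $\lambda$ to $\lambda'$. This bounds the number of new sides by $N$.

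(b) Separate $\lambda$ from $\lambda'$ by two radial segments and an arc of radius $1-3h/2$. By (K2) and the Koebe distortion theorem, this curve can be chosen with image in $B(f(0),C_hr)$. Every crossing of the collar meets that ball. By (K1), it also has Euclidean diameter at least $c_hr$.

For $j\le r$, cover the ball by at most $j$ discs of radius $C_hr/\sqrt j\ge1$. There are at most $4^j$ multisets of $j$ such discs. By \eqref{arm} and the BK inequality \cite{BK}, the probability of $j$ disjoint crossings of a given colour is at most $(C_hj^{-\alpha/2})^j$. This gives the stated tail bound. For a suitable fixed $j$ the probability is at most $1/2$, and another use of the BK inequality gives $\E N\le C_h$.

(c) Let $J$ be a connected set of Euclidean diameter at most $d$ that touches four sides of $\Pi^*$. By (K1) its diameter in the disc is at most $t=C\sqrt{d/r}$, and we may assume that $t$ is small compared with $h$.

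By the description in (a), $J$ has edges on four of the arcs. Such a small set touches at most two sides of $\Pi'$, and cannot come near both ends of a crosscut $\lambda'$. So $m\ge4$ for some cap, and three consecutive arcs $S_i$ have edges in a subarc $\lambda''\subset\lambda'$ of diameter at most $Ct$. These three do not include both $S_1$ and $S_m$. By symmetry, assume that they do not include $S_m$.

Their roots provide three monochrome paths in $Q$, of alternating colours, that end on $\lambda''$. Each starts on $\lambda$ or, if it has the right colour, on the lower lateral boundary.

Let $\Gamma_0$ be the lower lateral boundary. Let $\Gamma_{k+1}$ be the lowest path from $\lambda$ to $\lambda'$ that lies above $\Gamma_k$ and has the opposite colour. Let $z_k$ be the end of $\Gamma_k$ on $\lambda'$. A path of the kind just described that ends above $z_k$, and below $z_{k+1}$ if this exists, has the colour of $\Gamma_k$. Hence two consecutive points $z_k,z_{k+1}$, with $k\ge1$, lie in $\lambda''$.

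Given $\Gamma_1,\dots,\Gamma_k$, the cells above $\Gamma_k$ are unconditioned. By \eqref{discarm}, the conditional probability that $\Gamma_{k+1}$ exists and ends within $Ct$ of $z_k$ is at most $C(t/h)^c$. Sum over $k$ and use $\E N\le C_h$.
\end{proof}

By our choice of $\gamma$, Lemma \ref{caps} implies
\begin{equation}\label{capmoments}
\E\big[\mathbf 1_{N<r}\,G(\kappa(\Pi)+N)^4\big]\le C_h,\qquad \E\big(r/w(\Pi^*)\big)^{4\gamma}\le C_h,\qquad r^\gamma P(N\ge r)\le C_h .
\end{equation}
For the first bound, note that $G(\kappa(\Pi)+k)^4\le C_h^k\,k^{8\gamma k/\alpha}$ for $k\ge1$, and that $8\gamma/\alpha<\alpha/4$.

\begin{proof}[Proof of Lemma \ref{cutting}]
Take $\Pi'=\Pi$ and $h=\sigma/100$. Take caps at two different corners, with each arc $I$ reduced to a point. Explore one cap under $P$ and the other under $P'$, and apply Lemma \ref{identity}. In each of the three terms, $\Pi^*$ misses a set $V\setminus Q$. By the Koebe theorem this set has area at least $c_\sigma r^2$. Use the hypothesis on $\Pi^*$ when $N<r$, and the trivial bound $2$ otherwise. Then \eqref{capmoments} gives the result.
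\end{proof}

\subsection{Moving the Boundary}

Let $\widetilde\Pi$ be $\rho$-close to $\Pi$ and lie in its interior. Near the midpoint of each side, join $\partial\widetilde\Pi$ to $\partial\Pi$ by a path of edges of diameter at most $C\rho$ that meets the two boundaries only at its ends. These paths cut $\Pi\setminus\widetilde\Pi$ into one part for each corner. Remove the parts one at a time, colouring each path like its side. This gives a chain of $C\rho$-close polygons from $\Pi$ to $\widetilde\Pi$.

Fix consecutive members $\Pi'\supset\Pi''$ of the chain, and let $y$ be the corner at which they differ. Let $I$ be the arc between the midpoints of the two sides at $y$. The two polygons coincide outside $Z(h/2)$. So they have caps $V'\supset V''$ with the same $\lambda$, $\lambda'$, collar and bulk.

\begin{lemma}[Stability of the Cap]\label{stability}
There is an event $\mathcal E$, depending only on $V'$, with $P(\mathcal E^c)\le C_h\rho^c$. On $\mathcal E$ the patterns of $\Pi'$ and $\Pi''$ agree for every colouring of the bulk.
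\end{lemma}
\begin{proof}
Let $b'$ and $b''$ be the blue sides at $y$ of $\Pi'$ and $\Pi''$. Let $\mathcal E$ be the event that every blue path in $V''$ from $\lambda'$ to $b''$ is connected to $b'$ by blue cells of $V'$, and that the same holds for yellow. On $\mathcal E$, every link of $\Pi''$ is a link of $\Pi'$. The two patterns have the same number of classes, so they are equal.

To bound the probability, we use the argument of \cite[Lemma 5.1]{SS}. Let $\Gamma_1,\Gamma_2,\dots$ be the successive disjoint blue paths in $V''$ from $\lambda'$ to $b''$, each as close as possible to the yellow side. Every blue path from $\lambda'$ to $b''$ meets one of them. If $\Gamma_k$ does not already touch $b'$, it ends at a point $z\in Z(h/2)$ and so crosses the collar. There are at most $N$ such paths.

Given $\Gamma_1,\dots,\Gamma_k$, the cells beyond $\Gamma_k$ and the cells of $V'\setminus V''$ are unconditioned. Suppose that $\Gamma_k$ is not connected to $b'$. By duality, a yellow path starting on $\lambda'$ between $\Gamma_k$ and $b'$ separates them in $V'$. Both boundaries are $C\rho$-close to the circle. So this path must pass within $C\rho$ of $z$, and until it first does so it uses only unconditioned cells. By \eqref{discarm}, this has conditional probability at most $C(\rho/h)^c$. Sum over $k$ and over both colours.
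\end{proof}

\begin{proof}[Proof of Lemma \ref{moving}]
The chain has at most $2M+2$ steps, so it suffices to treat one step. Let $g$ be a function on patterns with $|g|\le1$, and put
\[
X=g(\text{pattern of }\Pi')-g(\text{pattern of }\Pi'').
\]
We must bound $r^\gamma|\Delta_X(\varnothing)|$.

Let $\eta$ be the cap exploration of $V'$ under $P'$. Let $x$ be a corner two steps away from $y$. Its sides $s_1,s_2$ differ from the two sides at $y$. Let $\xi$ be the corner exploration from $x$ under $P$, in the set $U$ of cells that do not meet $Z(3h)$. This is the same procedure in $\Pi'$ and in $\Pi''$. We estimate the three terms of Lemma \ref{identity}.

\emph{The term $\Delta_X(\xi)$.} We apply \eqref{pieces} to each of the two polygons. By \eqref{wr} and \eqref{moment}, the least width $w_*$ of their pieces satisfies $\E(r/w_*)^{2\gamma}\le C_\sigma$. If $\xi$ succeeds, the sum over the pieces is at most $\kappa D_{\kappa-1}w_*^{-\gamma}$.

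If $\xi$ fails, the next cell $v$ meets $Z(3h)$ and is joined to $s_1$ by a monochrome path. By \eqref{discarm}, the probability that $v$ is within $\sqrt h$ of $y$ is at most $C_\sigma h^c$. On this event we use the bound $\kappa D_Mw_*^{-\gamma}$.

Otherwise, go from the current corner through $v$, and then radially outward inside $Z(3h)$. This gives a crosscut of the remaining piece, of diameter at most $4h$, that ends on one of the sides at $y$. Call this side $b$, and call the other side at $y$ $b^*$. The distance from the crosscut to $b^*$ is at least $\sqrt h/2$. The crosscut separates $b^*$ from one of $s_1,s_2$, say $s_1$. The sides $s_1$ and $b^*$ are not adjacent, because $s_2$ and $b$ lie between them. Every curve joining them crosses an annulus with radii $4h$ and $\sqrt h/2$. So Lemma \ref{neck} applies to the piece, with $L=c\log(1/h)-C$.

Combining these cases by Cauchy--Schwarz gives
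\begin{equation}\label{first}
r^\gamma\,\E|\Delta_X(\xi)|\le C_\sigma\big(D_{\kappa-1}+h^cD_M\big).
\end{equation}

\emph{The terms $\Delta_X(\eta)$ and $\Delta_X(\xi\cup\eta)$.} Suppose that the $P'$-colouring which produces $\eta$ lies in $\mathcal E$. By Lemmas \ref{caps}(a) and \ref{stability}, $X$ then vanishes for every colouring that extends $\eta$. So both terms are zero.

In general, $\Pi'$ and $\Pi''$ leave the same pieces, and their total complexity is at most $\kappa+N$. To bound their widths, let $J$ be a connected set of Euclidean diameter at most $d$ touching four sides of a piece of $\xi\cup\eta$. We may assume that $d$ is small compared with $h^2r$.
\begin{itemize}
\item If $J$ is not adjacent to $\xi$, it touches four sides of $\Pi^*$, by Lemma \ref{roots}.
\item If $J$ is adjacent to $\xi$, it is not adjacent to the cap, by (K1). The second part of Lemma \ref{junction}, applied to the peeling of $\Pi^\circ$, then shows that $\mathcal B_\xi(d+1)$ occurs.
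\end{itemize}
So the least width $w_*$ of the pieces satisfies $\E(r/w_*)^{4\gamma}\le C_h$. Use Corollary \ref{growth} when $N<r$, and the trivial bound otherwise. H\"older's inequality, \eqref{capmoments} and Lemma \ref{stability} give
\begin{equation}\label{second}
r^\gamma\,\E\big(|\Delta_X(\eta)|+|\Delta_X(\xi\cup\eta)|\big)\le C_h\big(\rho^cD_M+1\big).
\end{equation}

Choose first $h$ and then $\rho$ so that the coefficients of $D_M$ in \eqref{first} and \eqref{second} are as small as required. Finally choose $r_0$ large. Since $D_{\kappa-1}\ge1$, the lemma follows.
\end{proof}

\section{The Models}\label{models}

\subsection{Planar Lattices}\label{lattices}

Site or bond percolation on a locally finite planar graph with faces of bounded diameter is a model in our sense, after a change of scale. Subdivide the edges, and triangulate the drawing so that the subdivided graph is an induced subgraph. Take the dual tiling. The cells at the sites, or at one interior point of each bond, are random. The other cells on the graph are surely blue, and all remaining cells are surely yellow.

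Two drawings in general position fit into one such triangulation, so any two models can be put on a common tiling. For a model already given on a tiling, apply this construction to its adjacency graph. Monochrome paths before and after the construction correspond to within a bounded distance. So \eqref{arm} persists, with $C_0$ multiplied by an absolute constant.

Boundary displacements of size $o(r)$ do not affect limits. Indeed, take two polygons within $o(r)$ of the same translate of $rT$. By Rad\'o's theorem, for every $\rho$ they eventually contain a common $\rho$-close polygon. By Lemma \ref{stability}, applied along the chain, their patterns agree with probability tending to one. The same argument gives equicontinuity in $T$. It follows that passing to a common tiling does not change a scaling limit. It also follows, by a diagonal argument, that a periodic model in $\M$ has a limit in $\Lim$ along a subsequence of any sequence of scales tending to infinity.

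The bound \eqref{arm} is a consequence of box-crossing estimates for both colours. These hold at the critical point of the classical symmetric lattices, including site percolation on $\mathbb Z^2$ \cite{R,K}. In particular, \emph{the set of subsequential scaling limits of critical site percolation on $\mathbb Z^2$ has finite box-counting dimension}.

\subsection{Convergence to SLE$_6$}

Choose $C_0$ and $\alpha$ so that $\M$ also contains critical site percolation on the triangular lattice. That model has a scale invariant limit $\pi_6$ \cite{S1,CN}.

\begin{cor}
Let $P\in\M$ be periodic. Suppose that, for each of the finitely many shapes $T\in\T$, the law of the pattern in copies of $T$ at scale $r$ converges as $r\to\infty$. Then it converges for every shape, and the limit is scale invariant. If the limits for $T\in\T$ are $\pi_6(T)$, then $P$ satisfies Cardy's Formula, and its exploration path in a Jordan domain converges to SLE$_6$.
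\end{cor}
\begin{proof}
All subsequential limits, and all their dilates, agree on the dilates of the members of $\T$. By part (iii) of the Main Theorem they coincide. In the second case they equal $\pi_6$, so Cardy's Formula holds for every shape with four sides.

Let $\Pi$ be a $\sigma$-regular polygon with four corners and large $r$. As in Step I, it contains a $\rho$-close copy of one of finitely many shapes. As $\rho\to0$, the two conformal moduli become equal, and so do the two crossing probabilities, by Lemma \ref{stability}. Hence Cardy's Formula holds uniformly over $\sigma$-regular polygons with four corners as $r\to\infty$. These include the slit domains left by the exploration path. The bound \eqref{arm} gives the annulus condition of \cite{KS}, so subsequential limits of the path are Loewner curves. The martingale argument of \cite{S2} and \cite[\S2.4]{BCL1} identifies them as SLE$_6$.
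\end{proof}

The members of $\T$ are obtained by compactness, and some may have more than four sides. We have not verified the hypothesis of the corollary for any new lattice. It remains open to show that the finite dimensional set $\Lim$ contains only linear images of $\pi_6$.

\end{document}
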